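\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hs}{\mathfrak{h}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\BS}{BS}

\title{On atoroidal free-by-free groups which are not hyperbolic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
\noindent We construct infinitely many groups with a finite $2$-dimensional classifying space which have no Baumslag--Solitar subgroups and are not Gromov hyperbolic.
\end{abstract}

\section{Introduction}

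By Thurston's hyperbolization theorem, the mapping torus of a homeomorphism of a closed hyperbolic surface is hyperbolic unless its fundamental group contains $\Z^2$.
Brinkmann \cite{Brinkmann} proved the analogous statement for automorphisms of free groups.
Mutanguha \cite{Mutanguha} extended it to injective endomorphisms, where one must exclude the Baumslag--Solitar groups
$$\BS(m,n)=\langle a,t\mid ta^mt^{-1}=a^n\rangle,\qquad m,n\neq 0.$$

These results are cases of a question usually attributed to Gromov, which opens Bestvina's problem list \cite[Q 1.1]{Bestvina}: is a group with a finite classifying space and no Baumslag--Solitar subgroups necessarily hyperbolic?
Brady \cite{Brady} showed that finite presentability is not enough.
The question itself was answered more than twenty years later in \cite{IMM}.

\begin{thm}[Italiano--Martelli--Migliorini]\label{thm:IMM}
There is a hyperbolic group containing a subgroup which has a finite classifying space and is not hyperbolic.
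\end{thm}

The subgroup in Theorem \ref{thm:IMM} comes from the fiber of a hyperbolic $5$-manifold and has cohomological dimension $4$.
This leaves the case of dimension $2$, which is the setting of the theorems of Brinkmann and Mutanguha; see \cite{GKL} for a discussion.
In what follows, a free-by-free group is an extension of one finitely generated free group by another.

\begin{ques}\label{ques:main}
Suppose that $H$ has a finite $2$-dimensional classifying space and no Baumslag--Solitar subgroups.
Is $H$ hyperbolic?
What if $H$ is free-by-free?
What if $H$ is a subgroup of a hyperbolic group?
\end{ques}

One reason to expect a positive answer is Gersten's theorem \cite{Gersten} that finitely presented subgroups of hyperbolic groups of cohomological dimension $2$ are hyperbolic.
To our knowledge all three parts of Question \ref{ques:main} have remained open.
In this paper we give a negative answer to each of them.

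\vspace{.5cm}

Our approach has a parallel in the construction of atoroidal surface bundles over surfaces, so we first describe that construction.
Kent--Leininger \cite{KL} represent the figure-eight knot group in the mapping class group of a punctured torus, and then restrict to subgroups.
The loops around the punctures are preserved by the monodromy, so they give rise to tori, and these are removed using branched covers.
Lafont--Miller--Ruffoni \cite[\S 3]{LMR} carry out the last step for the entire ambient group at once.
They use a finite cover, built from the field $\F_p$, in which every invariant loop unwraps, and they cap off the elevations.
They then determine the signature of the bundle attached to a subgroup from the way that subgroup sits in the ambient group.
See \cite{DDLRS,LRS} for later work on surface bundles in this direction.

The theorems of \cite{LMR} concern surfaces and do not apply to our setting, but our construction has a similar description, with graphs as fibers.
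Our ambient group is the commutator subgroup $G_\Lambda$ of the right-angled Coxeter group defined by a graph $\Lambda$, and the invariant loops are those preserved by wall stabilizers.
We unwrap these loops in a cover of degree $p$, and then we cut the elevations open instead of capping them off (see Remark \ref{rem:cover}).
A generic choice of parameters in $\F_p$ guarantees that no other loop is invariant.
The outcome is the following.

\begin{thm}\label{thm:general}
Let $\Lambda$ be a finite bipartite graph with at least one edge and no cycle of length $4$.
Then for infinitely many $r$ there is an injective homomorphism $\rho:G_\Lambda\to\Out(F_r)$ such that no non-trivial element of the image fixes a non-trivial conjugacy class of $F_r$.

Moreover, the associated extension $1\to F_r\to E_\rho\to G_\Lambda\to 1$ is hyperbolic.
\end{thm}

For a suitable $\Lambda$, the group $G_\Lambda$ is free-by-cyclic.
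Restricting $\rho$ to the free normal subgroup gives our main result.

\begin{thm}\label{thm:main}
There are infinitely many isomorphism types of free-by-free groups $H$ such that:
\begin{enumerate}[(1)]
\item $H$ is the fundamental group of a finite aspherical $2$-complex,
\item $H$ contains no Baumslag--Solitar subgroup,
\item $H$ is not hyperbolic,
\item $H$ is a normal subgroup, with quotient $\Z$, of a hyperbolic group of cohomological dimension $3$.
\end{enumerate}
\end{thm}

Both dimensions in Theorem \ref{thm:main} are the smallest possible.
Indeed, groups of dimension $1$ are free, and Gersten's theorem rules out an ambient hyperbolic group of dimension $2$.

Since a $2$-complex can be thickened to a $4$-manifold, we also obtain a statement about manifolds, which is proved in Appendix \ref{appendix}.
As in \cite{LMR}, we call a manifold atoroidal if its fundamental group does not contain $\Z^2$.

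\begin{cor}\label{cor:manifold}
There are infinitely many homeomorphism types of closed, oriented, aspherical, atoroidal $4$-manifolds of signature $0$ whose fundamental groups are not hyperbolic.
\end{cor}

Our homotopy equivalences rearrange the edges at a vertex with no regard for a cyclic order, so they do not come from homeomorphisms of a surface.
In particular, we make no claim about surface-by-free groups.

\section{Background}\label{sec:background}

\subsection{Hyperbolic groups and extensions of free groups}

Throughout, $F$ is a free group of finite rank at least $3$, and $\|\alpha\|$ is the length of a conjugacy class $\alpha$ in a fixed basis.
A homomorphism $\rho:G\to\Out(F)$ determines an extension
$$1\to F\to E_\rho\to G\to 1,$$
obtained by pulling back $\Aut(F)\to\Out(F)$.
We say that $\rho$ is \emph{purely atoroidal} if $\rho(g)\alpha\neq\alpha$ for every $g\neq 1$ and every non-trivial conjugacy class $\alpha$.
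Such a $\rho$ is injective.

\begin{lem}\label{lem:noBS}
If $G$ is torsion free and hyperbolic and $\rho$ is purely atoroidal, then $E_\rho$ has no Baumslag--Solitar subgroups.
\end{lem}

\begin{proof}
Neither $F$ nor $G$ contains $\Z^2$.
Hence a copy of $\Z^2$ in $E_\rho$ would contain a non-trivial element of $F$ and an element with image $g\neq1$ in $G$.
Then $\rho(g)$ would fix a non-trivial conjugacy class, so there is no such copy.

Now suppose that $\BS(m,n)=\langle a,t\rangle$ lies in $E_\rho$.
If $a$ has non-trivial image in $G$, then comparing stable lengths in $G$ gives $|m|=|n|$.
If $a\in F$, write $a=b^k$ where $b$ is not a proper power in $F$.
Then $tbt^{-1}$ is not a proper power either, and $(tbt^{-1})^{km}=b^{kn}$, so again $|m|=|n|$.
In both cases $\langle a^m,t^2\rangle\cong\Z^2$, a contradiction.
\end{proof}

To prove that an extension is hyperbolic we use the following criterion.
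It is \cite[Prop 8.1]{DT} together with the combination theorem of Mj--Sardar \cite{MS}.
Parts (1)--(3) of Theorem \ref{thm:main} do not depend on it.

\begin{thm}[Dowdall--Taylor]\label{thm:DT}
Let $G<\Out(F)$ be a hyperbolic group with word length $|\cdot|$.
Suppose that there is an $M$ such that
$$2\|\alpha\|\le\max\{\|g_1\alpha\|,\|g_2^{-1}\alpha\|\}$$
for all conjugacy classes $\alpha$ and all $g_1,g_2\in G$ with $|g_1|,|g_2|\ge M$ and $|g_1g_2|=|g_1|+|g_2|$.
Then the preimage of $G$ in $\Aut(F)$ is hyperbolic.
\end{thm}

To prove that a group is not hyperbolic we use its automorphisms, as is done in \cite{IMM}.
The next statement is well known.

\begin{prop}\label{prop:nothyp}
Let $H$ be a torsion free hyperbolic group which has a non-trivial, finitely generated, normal subgroup of infinite index.
Then $H\rtimes_\phi\Z$ contains $\Z^2$ for every $\phi\in\Aut(H)$.
\end{prop}

\begin{proof}
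Such a normal subgroup does not exist in $\Z$, in a hyperbolic surface group, or in a non-trivial free product \cite{Baumslag}.
So $H$ is not a surface group, and it is one-ended by Stallings' theorem.

If $H$ does not split over $\Z$, then $\Out(H)$ is finite by work of Paulin and Rips \cite{Paulin,BF}.
If $H$ does split over $\Z$, then its canonical JSJ splitting \cite{Bowditch} is non-trivial.
In that case $\phi$ permutes the finitely many conjugacy classes of edge groups, which are infinite cyclic.
Either way, a positive power of $\phi$ fixes a non-trivial conjugacy class of $H$, and this gives a copy of $\Z^2$.
\end{proof}

\subsection{Recollections on square complexes}\label{sec:squares}

Let $\Lambda$ be as in Theorem \ref{thm:general}.
We call its vertices \emph{colors}, and we call the two parts $I,J$ of a fixed bipartition its \emph{sides}.
Since $\Lambda$ has no cycle of length $4$, two distinct colors have at most one common neighbor.

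Let $X$ be the subcomplex of the cube $[0,1]^{I\cup J}$ consisting of the $1$-skeleton together with all squares whose two directions are adjacent in $\Lambda$.
We identify the vertices of $X$ with elements $\eps\in(\Z/2)^{I\cup J}$, and write $\eps+s$ for the result of changing the coordinate $s$.
The universal cover $\widetilde X$ is the Davis complex of the right-angled Coxeter group of $\Lambda$, and $\pi_1(X)=G_\Lambda$.
Every vertex link is a copy of $\Lambda$, so $\widetilde X$ is CAT(0) and $G_\Lambda$ is torsion free and hyperbolic; see \cite{Davis}.

Each edge and each wall (that is, hyperplane) of $\widetilde X$ has a color.
Walls which cross have adjacent colors.
In particular, distinct walls whose colors are on the same side are disjoint.
For a vertex $x$ of $\widetilde X$, let $xs$ be its neighbor across the edge of color $s$, and let $\hs(x,s)$ be the half-space which contains $x$ but not $xs$.
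We write $\partial\hs$ for the wall of a half-space $\hs$, and $\hs^c$ for the opposite half-space.
An inclusion $\hs'\subsetneq\hs$ is \emph{tight} if no half-space lies strictly between the two.

Carriers of walls and intervals between vertices are convex.
Disjoint convex subcomplexes are separated by a wall, and finitely many convex subcomplexes which meet pairwise have a common vertex (the Helly property); see for instance \cite{Sageev}.
We will use the following standard facts.
\begin{enumerate}[(W1)]
\item If $\hs(x,s)=\hs(x',s)$, then $x$ and $x'$ are joined by a path all of whose colors are adjacent to $s$.
\item If $\hs'\subsetneq\hs$ is tight, then the carriers of their walls meet.
For any common vertex $x$ of the carriers, we have $\hs=\hs(x,s)$ and $\hs'=\hs(xt,t)$, where $s,t$ are distinct and non-adjacent.
\item If $x\in\hs$, then $\hs(x,s)\subseteq\hs$ for some color $s$.
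\end{enumerate}

Finally, we need the following case of the Morse theory of \cite{BB}.

\begin{thm}[Bestvina--Brady]\label{thm:BB}
Orient the edges of $X$ so that opposite sides of each square are parallel.
Suppose that in every vertex link, the outgoing edges span a non-empty tree and so do the incoming edges.
Then $\pi_1(X)\cong Q\rtimes\Z$, where $Q$ is a finitely generated free group.
\end{thm}

Indeed, the orientations define a circle valued Morse function with contractible ascending and descending links.
The corresponding infinite cyclic cover is therefore homotopy equivalent to a level set, which is a finite graph.

\section{Finding purely atoroidal representations of \texorpdfstring{$G_\Lambda$}{G}}\label{sec:construction}

In this section we attach a finite graph $\Gamma_\eps$ to each vertex $\eps$ of $X$, and a homotopy equivalence to each edge, in such a way that the squares commute.
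We then show that the resulting monodromy stretches every loop exponentially.

\subsection{The fibers}

For a vertex $\eps$ of $X$ and a side $K\in\{I,J\}$, let $\eps_K\in(\Z/2)^K$ be the restriction of $\eps$ to $K$.
For a color $s$, define
$$\pi_s(\eps)=\sum_t\eps_t\in\Z/2,$$
where $t$ runs over the colors on the side opposite to $s$ which are not adjacent to $s$.
If $s\notin K$, this depends only on $y=\eps_K$, and we also write it as $\pi_s(y)$.

We begin by choosing some parameters.
Take independent indeterminates
$$\lambda_{K,y},\qquad \mu_{s,a},\qquad \beta_{K,y,s,a},\qquad \beta'_{K,y,s,a},$$
where $K$ is a side, $y\in(\Z/2)^K$, $s$ is any color, and $a\in\Z/2$.
A \emph{class} is a triple $c=(s,a,\eta)$ with $\eta\in\{0,1\}$.
Define linear forms $b_{K,y}(c)$ by $b_{K,y}(s,a,0)=\beta_{K,y,s,a}$ and
\begin{equation}\label{eqn:b}
b_{K,y}(s,a,1)=\begin{cases}
\beta_{K,y,s,a}+\mu_{s,a}, & s\in K,\\
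\beta_{K,y,s,a}, & s\notin K\text{ and }\pi_s(y)=a,\\
\beta'_{K,y,s,a}, & s\notin K\text{ and }\pi_s(y)\neq a.
\end{cases}
\end{equation}
Consider the finitely many polynomials
\begin{equation}\label{eqn:poly}
\lambda_{K,y'}\bigl(i\mu_{s,a}-b_{K,y}(c)+b_{K,y}(c')\bigr)-\lambda_{K,y}\bigl(i'\mu_{s,a}-b_{K,y'}(c)+b_{K,y'}(c')\bigr).
\end{equation}
Here $s\in K$, $a\in\Z/2$, $y'=y+s$, the classes $c,c'$ are arbitrary, and $i,i'$ are integers with $|i|,|i'|\le4$.
Such a polynomial is zero only if both expressions in parentheses are zero as linear forms, because $\lambda_{K,y}$ and $\lambda_{K,y'}$ are distinct indeterminates which occur in neither.

Assign non-zero integer values to the indeterminates so that every non-zero polynomial \eqref{eqn:poly} takes a non-zero value.
Let $p$ be a prime which divides none of the assigned integers and none of these values.
All sufficiently large primes have this property.

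We now define the bipartite graph $\Gamma_\eps$.
Its vertex set is $V_I\sqcup V_J$, where $V_I$ and $V_J$ are copies of $\F_p$.
It has one edge $(c,z)$ for each class $c$ and each $z\in\F_p\setminus\{0\}$.
For each side $K$, this edge has one endpoint in $V_K$, called its \emph{$K$-end}, which is
\begin{equation}\label{eqn:end}
\lambda_{K,y}\,z+b_{K,y}(c)\in V_K,\qquad y=\eps_K.
\end{equation}
Thus all of the graphs $\Gamma_\eps$ have the same edge set, and the $K$-ends depend only on $\eps_K$.

We call $\{(s,a,0,z),(s,a,1,z)\}$ a \emph{pair} of color $s$, and we say that it is \emph{active} at $\eps$ if $a=\pi_s(\eps)$.
Suppose that it is active and that $s\in K$.
By \eqref{eqn:b}, its two edges share their endpoint outside $V_K$, and their $K$-ends are $h$ and $h+\mu_{s,a}$ for some $h\in V_K$.
They therefore form a path of length $2$, which we call an \emph{$s$-step}, in either direction.

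As $z$ varies, $h$ takes every value in $\F_p$ but one.
So the $p-1$ active pairs of color $s$ join the $p$ points of $V_K$ in a line.
In particular, $\Gamma_\eps$ is connected, and
\begin{equation}\label{eqn:line}
\parbox{0.8\textwidth}{a non-empty reduced concatenation of $s$-steps is not closed, and it consists of at most $p-1$ steps.}
\end{equation}
The rank of $\pi_1(\Gamma_\eps)$ is
\begin{equation}\label{eqn:rank}
r=4(|I|+|J|)(p-1)-2p+1.
\end{equation}

\begin{rem}\label{rem:cover}
If the edges with $z=0$ were included, then $\Gamma_\eps$ would be a cyclic cover of degree $p$ of the graph with two vertices and one edge for each class.
The active pairs of color $s$ would form the unique elevation of a loop of length $2$.
That elevation would be preserved by the stabilizer of a wall of color $s$, and so it would produce a torus whenever the stabilizer is infinite.
Omitting $z=0$ cuts it open.
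This plays the role that filling in the punctures of a cover plays in \cite[\S 3]{LMR}.
\end{rem}

\subsection{The monodromy}

Let $s\in K$.
Define $\Delta_{\eps,s}$ to be the graph obtained from $\Gamma_\eps$ by identifying all of $V_K$ to a single vertex $v$, and identifying the two edges of each active pair of color $s$.
If $t$ is adjacent to $s$, define $\Theta_{\eps,s,t}$ by making these identifications for both $s$ and $t$.

\begin{lem}\label{lem:quotients}
The quotient maps $\Gamma_\eps\to\Delta_{\eps,s}\to\Theta_{\eps,s,t}$ are homotopy equivalences.
Moreover, $\Delta_{\eps,s}=\Delta_{\eps+s,s}$, and $\Theta_{\eps,s,t}$ is the same graph at all four corners $\eps$, $\eps+s$, $\eps+t$, $\eps+s+t$.
\end{lem}

\begin{proof}
Subdivide the edges of each active pair of color $s$, and fold together the two halves at their common endpoint.
The other endpoints of these halves are distinct, so each fold is a homotopy equivalence.
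The remaining halves now form an embedded arc containing $V_K$, and collapsing this arc gives $\Delta_{\eps,s}$.
The composite map is homotopic to the quotient map.
The same argument applies to the active pairs of color $t$ in $\Delta_{\eps,s}$.

Passing from $\eps$ to $\eps+s$ changes only the $K$-ends of edges, and these are all identified in $\Delta_{\eps,s}$.
It does not change $\pi_s$.
It does not change $\pi_t$ either, as $t$ is adjacent to $s$.
The same holds with $s$ and $t$ exchanged, which proves the last statement.
\end{proof}

To the edge of $X$ from $\eps$ to $\eps+s$ we assign the homotopy equivalence
$$\Gamma_\eps\longrightarrow\Delta_{\eps,s}\longleftarrow\Gamma_{\eps+s}.$$
By Lemma \ref{lem:quotients}, the four equivalences around a square commute up to homotopy with the equivalences to $\Theta_{\eps,s,t}$.
Their composite is therefore homotopic to the identity.
Writing $F=\pi_1(\Gamma_0)$, we obtain a monodromy homomorphism
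$$\rho:G_\Lambda\to\Out(F).$$

For a vertex $x$ of $\widetilde X$ lying over $\eps$, we write $\Gamma_x=\Gamma_\eps$ and $\Delta_{x,s}=\Delta_{\eps,s}$.
Fix a vertex $o$ over $0$ and a non-trivial conjugacy class $\alpha$ of $F$.
Transporting $\alpha$ along any path from $o$ to $x$ gives a free homotopy class in $\Gamma_x$.
Let $\alpha_x$ be its cyclically reduced representative, and let $L(x)\geq 1$ be the length of $\alpha_x$.
Then $L(go)$ is the length of $\rho(g)^{-1}\alpha$ in $\Gamma_0$.

\subsection{Crossing a wall}

We next compare $\alpha_x$ with $\alpha_{xs}$, where $s\in K$.
Both determine the same cyclically reduced loop $\alpha_{x,s}$ in $\Delta_{x,s}=\Delta_{xs,s}$.

A \emph{turn} in $\Delta_{x,s}$ is a path $(d,d')$ of length $2$ with middle vertex $v$ and with $d\neq d'$.
Every edge has exactly one endpoint at $v$, so $\alpha_{x,s}$ is a concatenation of turns.
Given a turn $(d,d')$, choose edges $e,e'$ of $\Gamma_x$ over $d,d'$ whose $K$-ends are as close as possible in the line of $s$-steps.
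The \emph{lift of the turn at $x$} is the path consisting of $e$, then the $s$-steps joining these two $K$-ends, and then $e'$.
This path is reduced, and its image in $\Delta_{x,s}$ is homotopic to $(d,d')$ relative to the endpoints.

There is no cancellation between the lifts of consecutive turns of $\alpha_{x,s}$, since there is none between the turns themselves.
It follows that \emph{$\alpha_x$ is the concatenation of the lifts at $x$ of the turns of $\alpha_{x,s}$}, and likewise at $xs$.
A lift has length between $2$ and $2p$, so
\begin{equation}\label{eqn:lipschitz}
L(xs)\le p\,L(x).
\end{equation}

We call a turn in $\Delta_{x,s}$ \emph{protected} if its edges form an active pair whose color $t$ is adjacent to $s$.
Such a pair is active at both $x$ and $xs$, so both lifts of a protected turn are $t$-steps.
The parameters were chosen so that every other turn is long on one side of the wall.

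\begin{lem}\label{lem:separation}
If a turn in $\Delta_{x,s}$ is not protected, then its lift at $x$ or its lift at $xs$ contains at least three $s$-steps.
\end{lem}

\begin{proof}
Let $x$ lie over $\eps$, and put $y=\eps_K$, $y'=y+s$ and $a=\pi_s(\eps)$.
Suppose that both lifts of a turn $(d,d')$ contain at most two $s$-steps.
Fix edges $(c,z)$ and $(c',z')$ over $d$ and $d'$.
Changing the choice of an edge over $d$ or $d'$ moves its $K$-end by one step.
Hence \eqref{eqn:end} gives integers $i,i'$ with $|i|,|i'|\le4$ such that, in $\F_p$,
\begin{align*}
\lambda_{K,y}(z-z')&=i\mu_{s,a}-b_{K,y}(c)+b_{K,y}(c'),\\
\lambda_{K,y'}(z-z')&=i'\mu_{s,a}-b_{K,y'}(c)+b_{K,y'}(c').
\end{align*}
The corresponding polynomial \eqref{eqn:poly} then has value $0$ modulo $p$, so it is the zero polynomial.
Thus both right hand sides are zero as linear forms.
In particular $z=z'$, and so $c\neq c'$.

By \eqref{eqn:b}, the linear form $b_{K,y}(c)-b_{K,y}(c')$ can be a multiple of $\mu_{s,a}$ in only two ways.
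The first is that $\{c,c'\}=\{(s,a,0),(s,a,1)\}$.
This would give $d=d'$, so it does not occur.
The second is that $\{c,c'\}=\{(t,a',0),(t,a',1)\}$, with $t\notin K$ and $\pi_t(y)=a'$.
Applying the same reasoning to $y'$ gives $\pi_t(y+s)=a'=\pi_t(y)$, so $t$ is adjacent to $s$.
Therefore the turn is protected.
\end{proof}

\subsection{Counting joints}

An \emph{$s$-joint} of $\alpha_x$ is an occurrence of two consecutive $s$-steps in $\alpha_x$.
Let $j(x,s)\le L(x)$ be the number of $s$-joints.
The next lemma is a ping-pong argument in the spirit of \cite{Koberda}: joints are preserved by commuting generators and multiplied by the others.

\begin{lem}\label{lem:doubling}
The number $j(x,s)$ depends only on the half-space $\hs=\hs(x,s)$.
Writing it as $j(\hs)$, we have:
\begin{enumerate}[(1)]
\item if $\hs'\subsetneq\hs$, then $j(\hs')\ge 2j(\hs)$,
\item if $x\in\hs$, then $L(x)\ge j(\hs)$.
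\end{enumerate}
\end{lem}

\begin{proof}
Let $t$ be adjacent to $s$.
The $s$-steps of $\alpha_x$ are precisely the lifts of the protected turns of color $s$ in $\alpha_{x,t}$, and the same is true of the $s$-steps of $\alpha_{xt}$.
So both $j(x,s)$ and $j(xt,s)$ count the occurrences of two consecutive turns of this kind.
The first statement now follows from (W1).

For (1), it is enough to treat a tight inclusion.
By (W2), we must show that $j(xt,t)\ge2j(x,s)$ when $s$ and $t$ are distinct and non-adjacent.
Let $K$ be the side of $t$.
In each $s$-joint of $\alpha_x$, choose two consecutive edges which meet in $V_K$, namely the middle two if $s\in K$ and the first two if $s\notin K$.
Distinct joints give distinct choices.

The chosen edges do not have color $t$.
They therefore form the entire lift at $x$ of a turn of $\alpha_{x,t}$, and this lift contains no $t$-step.
The turn is not protected, because $s$ is not adjacent to $t$.
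By Lemma \ref{lem:separation}, its lift at $xt$ contains at least three consecutive $t$-steps, and hence at least two $t$-joints.
This proves (1).

Finally, (2) follows from (1) and (W3).
\end{proof}

Conversely, a definite proportion of any loop is accounted for by joints.
Here we use the fact that $\Lambda$ has no cycle of length $4$, as well as the cut described in Remark \ref{rem:cover}.

\begin{lem}\label{lem:seed}
If $s$ and $t$ are distinct and non-adjacent, then for every vertex $x$,
$$L(x)\le 2p\,\bigl(j(x,s)+j(xs,s)+j(x,t)+j(xt,t)\bigr).$$
\end{lem}

\begin{proof}
Call an occurrence of an edge in $\alpha_x$ \emph{$s$-good} if it is the first or last edge of the lift of an unprotected turn of $\alpha_{x,s}$.
Each unprotected turn accounts for two $s$-good edges.
By Lemma \ref{lem:separation}, it also accounts for at least two $s$-joints in $\alpha_x$ or $\alpha_{xs}$.
So there are at most $j(x,s)+j(xs,s)$ edges which are $s$-good.
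The same holds for $t$.

An edge which is not $s$-good lies in a $u$-step of $\alpha_x$, where $u$ is equal or adjacent to $s$.
Hence an edge which is neither $s$-good nor $t$-good lies in a $u$-step, where $u$ is a common neighbor of $s$ and $t$.
There is at most one such color $u$.
By \eqref{eqn:line}, the loop $\alpha_x$ does not consist entirely of such edges, and at most $2p-2$ of them occur in a row.
The inequality follows.
\end{proof}

We can now show that lengths flare along geodesics.

\begin{prop}\label{prop:flare}
Let $M\ge8$.
Let $x_0$ be a vertex on a geodesic edge path in $\widetilde X$ from $x_-$ to $x_+$, at distance at least $M$ from both ends.
Then
$$L(x_-)+L(x_+)\ge\frac{2^{M/4}}{16p^8}\,L(x_0).$$
\end{prop}

\begin{proof}
Let $x_7$ be the vertex seven edges after $x_0$.
Among the seven walls crossed between them, four have colors on the same side, so their half-spaces containing $x_+$ are nested.
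Refining this chain, we find tight inclusions
$$\hs_1\supsetneq\hs_2\supsetneq\hs_3\supsetneq\hs_4$$
of half-spaces which contain $x_7$ but not $x_0$.

By (W2) and the Helly property, the carriers of $\partial\hs_2$ and $\partial\hs_3$ have a common vertex $x$ in the interval between $x_0$ and $x_7$.
We apply \eqref{eqn:lipschitz}, then Lemma \ref{lem:seed} at $x$, and then Lemma \ref{lem:doubling}(1), to get
\begin{equation}\label{eqn:middle}
\begin{split}
L(x_0)\le p^7L(x)&\le 2p^8\bigl(j(\hs_2)+j(\hs_2^c)+j(\hs_3^c)+j(\hs_3)\bigr)\\
&\le 4p^8\bigl(j(\hs_2^c)+j(\hs_3)\bigr).
\end{split}
\end{equation}

The geodesic crosses at least $M-7$ walls after $x_7$, and each of these walls enters $\hs_4$.
If such a wall crosses $\partial\hs_3$, then it must also cross $\partial\hs_4$.
Its color is then a common neighbor of the colors of $\partial\hs_3$ and $\partial\hs_4$.
These two colors are distinct by (W2), so they have at most one common neighbor.

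Consecutive edges of a geodesic have different colors.
Hence at least $(M-8)/2$ of the walls crossed after $x_7$ are disjoint from $\partial\hs_3$.
At least half of these have colors on the same side, and their half-spaces containing $x_+$ form a chain properly contained in $\hs_3$.
Lemma \ref{lem:doubling} now gives
$$L(x_+)\ge 2^{(M-8)/4}\,j(\hs_3).$$
The same argument applies to the walls crossed before $x_0$ and the tight inclusion $\hs_1^c\subsetneq\hs_2^c$.
It gives $L(x_-)\ge 2^{(M-8)/4}\,j(\hs_2^c)$.
Adding these two inequalities and using \eqref{eqn:middle} finishes the proof.
\end{proof}

\section{Proofs of Theorems \ref{thm:general} and \ref{thm:main}}

Theorem \ref{thm:general} follows quickly from Proposition \ref{prop:flare}.
For Theorem \ref{thm:main}, it then remains to choose $\Lambda$.

\begin{proof}[Proof of Theorem \ref{thm:general}]
Let $\rho$ be the homomorphism from Section \ref{sec:construction}.
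Since $p$ may be any large prime, \eqref{eqn:rank} gives infinitely many ranks $r$.

Suppose that $\rho(g)\alpha=\alpha$, where $g\neq1$ and $\alpha$ is non-trivial.
Then $L(g^no)=L(o)$ for all $n$.
As $g$ has infinite order, the distance from $o$ to $g^no$ tends to infinity.
For large $n$, Proposition \ref{prop:flare} then forces $L<1$ at a middle vertex of a geodesic from $o$ to $g^no$, which is impossible.
So $\rho$ is purely atoroidal, and in particular it is injective.

Fix a word metric on $G_\Lambda$.
The map $g\mapsto go$ is a quasi-isometry to the $1$-skeleton of $\widetilde X$, which is hyperbolic.
Hence there is a constant $R$ with the following property.
If $|g_1g_2|=|g_1|+|g_2|$, then any geodesic from $g_1^{-1}o$ to $g_2o$ contains a vertex $x_0$ within distance $R$ of $o$.

By \eqref{eqn:lipschitz}, we have $L(x_0)\ge p^{-R}L(o)$.
The distance from $x_0$ to either end tends to infinity with $\min\{|g_1|,|g_2|\}$.
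By Proposition \ref{prop:flare}, so does the ratio
$$\frac{L(g_1^{-1}o)+L(g_2o)}{L(o)},$$
uniformly in $\alpha$.
Up to a fixed multiplicative error, the three lengths here are $\|\rho(g_1)\alpha\|$, $\|\rho(g_2)^{-1}\alpha\|$ and $\|\alpha\|$.
Theorem \ref{thm:DT} therefore shows that $E_\rho$ is hyperbolic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We first build a graph $\Lambda$ to which Theorem \ref{thm:BB} applies.
Similar graphs are used by Lodha \cite{Lodha}, and the orientation below is a legal system in the sense of Jankiewicz--Norin--Wise \cite{JNW}.

Let $I=I_0\sqcup I_1$ and $J=J_0\sqcup J_1$, where each of the four pieces is a copy of $\Z/257$.
Partition $\{1,2,4,\dots,128\}$ into four sets $C_{ab}$ of size two, indexed by $a,b\in\Z/2$.
Join $i\in I_a$ to $i+c\in J_b$ for each $c\in C_{ab}$, and label this edge by $c$.

Edges with the same label are disjoint.
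So a cycle of length $4$ would have labels $c_1,\dots,c_4$ with $c_1\notin\{c_2,c_4\}$ and $c_1+c_3\equiv c_2+c_4\pmod{257}$.
Both sums lie between $2$ and $256$, so they would be equal.
This is impossible, since a sum of two powers of $2$ determines its summands.

As $257$ is prime, each $I_a\cup J_b$ spans a single cycle.
Delete one edge from each of these four cycles, and call the resulting graph $\Lambda$.
Then $\Lambda$ has no cycle of length $4$, and each $I_a\cup J_b$ spans a tree.

Let $\eps$ be a vertex of $X$, and let $a,b\in\Z/2$ be the sums of the coordinates of $\eps_I$ and $\eps_J$ respectively.
Declare the outgoing edges at $\eps$ to be those with colors in $I_a\cup J_b$.
Crossing an edge with color in $I$ changes $a$ and preserves $b$, and symmetrically for $J$.
So this rule orients every edge consistently, and opposite sides of a square are parallel.
The outgoing and incoming edges span the trees on $I_a\cup J_b$ and $I_{a+1}\cup J_{b+1}$.
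By Theorem \ref{thm:BB}, we have $G_\Lambda=Q\rtimes\Z$, where $Q$ is free of finite rank $k$.

The complex $X$ retracts onto the $1$-skeleton of $[0,1]^I$, so $G_\Lambda$ contains a non-abelian free group.
Hence $k\ge2$.

Now let $\rho:G_\Lambda\to\Out(F_r)$ be given by Theorem \ref{thm:general}, and let $H<E_\rho$ be the preimage of $Q$.
Then
$$H\cong F_r\rtimes Q\qquad\text{and}\qquad E_\rho\cong H\rtimes\Z.$$
A classifying space for $H$ is obtained from a rose with $r$ petals by attaching one mapping cylinder for each element of a basis of $Q$.
This proves (1).
Part (2) follows from Lemma \ref{lem:noBS}.

The group $H$ is torsion free, and $F_r$ is a finitely generated normal subgroup of infinite index.
If $H$ were hyperbolic, then $E_\rho$ would contain $\Z^2=\BS(1,1)$ by Proposition \ref{prop:nothyp}.
This contradicts Lemma \ref{lem:noBS}, which proves (3).

The group $E_\rho$ is hyperbolic by Theorem \ref{thm:general}.
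Its cohomological dimension is at most $3$ by (1).
By (3) and Gersten's theorem \cite{Gersten}, it is exactly $3$, which proves (4).

Finally, $\chi(H)=(r-1)(k-1)$, so different values of $r$ give non-isomorphic groups.
\end{proof}

\begin{rem}
Since $\chi(H)>0$, none of these groups is a one-relator group.
So Theorem \ref{thm:main} has no bearing on the case of Question \ref{ques:main} in which $H$ has a single defining relator.
\end{rem}

\appendix
\section{Appendix: closed aspherical \texorpdfstring{$4$}{4}-manifolds}\label{appendix}

Here we deduce Corollary \ref{cor:manifold} from Theorem \ref{thm:main} using the reflection group trick of Davis \cite[\S 11.1]{Davis}.
We also use the theorem of Przytycki--\'Swi\k{a}tkowski \cite{PS} that every closed $3$-manifold has a flag triangulation with no induced cycle of length $4$.

\begin{proof}[Proof of Corollary \ref{cor:manifold}]
Let $H$ be as in Theorem \ref{thm:main}.
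Thicken its classifying complex to a compact, oriented, aspherical $4$-manifold $N$ with $\pi_1(N)=H$.
Choose a flag triangulation $T$ of $\partial N$ with no induced cycle of length $4$.

Let $\widetilde T$ be the preimage of $T$ in the universal cover of $N$, and let $W$ be the right-angled Coxeter group of $\widetilde T$.
Any cycle of length $4$ in $\widetilde T$ projects to one in $T$.
The latter bounds two triangles, and these lift.
So $\widetilde T$ has no induced cycle of length $4$.
Every finite set of vertices of $\widetilde T$ therefore generates a hyperbolic subgroup of $W$, and hence $W$ does not contain $\Z^2$.

Let $n$ be the number of vertices of $T$.
The reflection group trick glues $2^n$ copies of $N$, indexed by $(\Z/2)^n$, along the cells dual to these vertices.
The result is a closed, oriented, aspherical $4$-manifold $M$ which retracts onto $N$.
Its fundamental group has finite index in $W\rtimes H$.
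A retract of a hyperbolic group is hyperbolic, so $\pi_1(M)$ is not hyperbolic.

Suppose that $W\rtimes H$ contains $\Z^2$.
Neither $W$ nor $H$ does, so some $h\neq1$ in $H$ preserves the conjugacy class in $W$ of some $w\neq1$.
Consider the vertices of $\widetilde T$ which appear in a shortest conjugate of $w$.
They form a finite non-empty set which depends only on the conjugacy class, so $h$ preserves this set.
This is impossible, because $h$ has infinite order and $H$ acts freely on $\widetilde T$.
Thus $M$ is atoroidal.

Splitting the copies of $N$ according to one coordinate of $(\Z/2)^n$ exhibits $M$ as the double of a compact manifold $M'$.
So $M$ bounds $M'\times[0,1]$, and its signature vanishes, as in \cite[\S 2.2]{LMR}.

Finally, the retraction gives $b_2(M)\ge b_2(H)\ge\chi(H)-1$.
Since $\chi(H)$ can be arbitrarily large, we obtain infinitely many homeomorphism types.
\end{proof}

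\end{document}
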